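# Laminar Jets and Asymptotic Behavior of Leray Solutions to the Stationary Navier–Stokes Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf u$ be a plane Leray solution that vanishes at infinity, has zero flux and is symmetric about an axis. We show that if its vorticity has one sign on a single half-circle, then $\mathbf u$ equals, up to a uniform error $o(|z|^{-1/3})$, the Schlichting–Bickley jet determined by the net force. Neither smallness nor an energy inequality is needed. Such solutions exist for all small multiples of any symmetric force with nonzero mean, and for a class of arbitrarily large forces. For these data this proves, at leading order, the conjecture of Guillod and Wittwer on the nonlinear resolution of the Stokes paradox. For axisymmetric three-dimensional flows without swirl, the same sign condition gives the sharp decay $|x|^{-1}$.

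## 1. Introduction

Let $\Omega$ be $\mathbb R^n$ or an exterior domain, $n=2,3$, and let $\mathbf f$ have bounded support. We call *Leray solution* a solution with $\nabla\mathbf u\in L^2(\Omega)$ of
$$
-\Delta\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla p=\mathbf f,\quad \operatorname{div}\mathbf u=0\ \text{ in }\Omega,\qquad \mathbf u|_{\partial\Omega}=\mathbf u_*,\qquad \mathbf u\to\mathbf 0\ \text{ at infinity}.\tag{1.1}
$$
How fast such a solution decays, and with what profile, is an old question [7].

For $n=3$, small data and solutions obeying the energy inequality, the rate is $|x|^{-1}$ (Galdi [6]) and the profile is a Landau jet (Korolev and Šverák [19]). Galdi [8] recently showed that this rate follows from the energy inequality together with the smallness of a scale-invariant norm of $\mathbf u$ on one sphere. These results are perturbative. Landau jets of large momentum satisfy the smallness condition on no sphere.

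For $n=2$ perturbation theory fails even for small data, as soon as the net force $M$ is not zero. The Stokes solution then grows at infinity, which is the Stokes paradox, and conservation of momentum prevents $\mathbf u$ from decaying faster than $|z|^{-1/2}$. Thus the local Reynolds number $|z||\mathbf u|$ is unbounded. The general theory [1, 9, 18] gives convergence at infinity without a rate. The solutions with zero limit constructed in [13, 16, 23] have zero net force; see also the survey [12]. From formal expansions and numerical computations, Guillod and Wittwer [14, Conjecture 1] conjectured that, for a large class of data with net force $M\mathbf e_1$, $M>0$, there is a solution whose leading term is the jet of Schlichting and Bickley [21, 2]:
$$
\mathcal U_M(x,y)=\begin{cases}6\beta^2x^{-1/3}\operatorname{sech}^2(\beta y/x^{2/3}),&x>0,\\ 0,&x\le0,\end{cases}\qquad \beta=(M/48)^{1/3}.\tag{1.2}
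$$

Our starting point is the one-sphere principle of [8], with *size* replaced by *sign*. Consider a plane Leray solution with zero flux that is symmetric about the $x$-axis. Suppose that its vorticity $\omega$ satisfies $y\,\omega\ge0$ on one circle surrounding the data. We prove in Theorem 4.1 that
$$
\mathbf u(z)=\mathcal U_M(z)\,\mathbf e_1+o(|z|^{-1/3})\quad\text{uniformly as }|z|\to\infty,\qquad z=(x,y).\tag{1.3}
$$
In Theorem 4.2 we construct such solutions for $\mathbf f=\epsilon\mathbf f_0$, where $\mathbf f_0\in C_0^\infty(\mathbb R^2)$ is any symmetric force with nonzero mean and $\epsilon$ is small. If $y\operatorname{curl}\mathbf f_0\ge0$, every $\epsilon>0$ is allowed. To our knowledge, (1.3) had not been established for any solution with $M\ne0$. For $n=3$, Theorem 5.1 gives the conclusion of [8] for axisymmetric flows without swirl whose vorticity has one sign on one sphere, with no smallness and no energy inequality.

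Symmetry and sign are essential to the proofs. We do not settle the decay problem for arbitrary Leray solutions, and we do not obtain the higher-order terms conjectured in [14].

Formula (1.3) says that Prandtl's approximation becomes exact far downstream, although the flow is not known to be close to a jet anywhere. Two things have to be excluded: momentum could travel outside the viscous layer, and the layer could contain a train of eddies. We exclude the first by showing that vorticity can neither cross many streamlines nor propagate back toward the origin. We exclude the second by a Liouville theorem for Euler flows with one-signed vorticity, in which stagnation points are allowed. In von Mises variables the limit problem is then the porous medium equation with a Dirac initial datum, which has only one solution.

Several ideas are borrowed. The monotonicity of the head pressure on curves of zero vorticity is due to Amick [1]. Symmetrization of the Biot–Savart kernel is familiar from vortex dynamics [17]. Our cut-off function is modeled on the Freidlin–Wentzell quasi-potential [5]. The Liouville theorem combines an infinitesimal Steiner symmetrization [3, 10] with the equation for the angle of the velocity used in [15, 11].

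Section 2 contains the estimates that come from the axis of symmetry. Section 3 proves decay and confinement of the vorticity. The plane theorems are proved in Section 4 and the three-dimensional one in Section 5. The Liouville theorem is proved in the Appendix.

## 2. Estimates on the axis of symmetry

We first fix the notation. We write $z=(x,y)$, $\bar z=(x,-y)$, $r=|z|$, $\mathbf u=(u,v)$, $\omega=v_x-u_y$ and $\nabla^\perp=(-\partial_y,\partial_x)$. Further, $H=\{y>0\}$, $B_R(z)$ is a disc, $B_R=B_R(0)$, and a superscript $+$ denotes intersection with $H$. A real number $a$ is identified with the point $(a,0)$. A field is *symmetric* if its first component is even and its second is odd in $y$. Constants $C$ may depend on the solution.

**Definition 2.1.** A plane Leray solution is *of jet type* if there is $R_0$ such that $B_{R_0}$ contains $\mathbb R^2\setminus\Omega$ and $\operatorname{supp}\mathbf f$, and

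- (a) $\mathbf u$ is symmetric and has zero flux through $\partial B_{R_0}$;
- (b) $y\,\omega\ge0$ on $\partial B_{R_0}$.

Its *net force* is $M=\int_{\partial B_{R_0}}(u\,\mathbf u\cdot\mathbf n+p\,n_1-\partial_nu)$.

The opposite sign in (b) is reduced to this one by the reflection $x\mapsto-x$.

Fix a solution of jet type. By (a) it has a stream function $\psi$, odd in $y$, with $u=\psi_y$, $v=-\psi_x$ and $-\Delta\psi=\omega$. After cutting off $\psi$ and $p$ inside $B_{R_0}$, we may assume that the solution is smooth in $\mathbb R^2$, with $\mathbf f\in C_0^\infty(B_{R_0})$ and $\int\mathbf f=M\mathbf e_1$.

All derivatives of $\mathbf u$ tend to zero at infinity, by interior regularity. The pressure has a finite limit [9], which we take to be zero. With $\Phi=p+\frac12|\mathbf u|^2$ we have
$$
\nabla\Phi=-\omega\nabla\psi+\nabla^\perp\omega+\mathbf f\ \text{ in }\mathbb R^2,\qquad \Delta\omega=\mathbf u\cdot\nabla\omega\ \text{ for }r\ge R_0.\tag{2.1}
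$$
The maximum principle gives $\omega\ge0$ in $E:=H\setminus\overline{B_{R_0}}$. In particular we may enlarge $R_0$, and we take $R_0\ge1$. On the axis $\Phi_x=-\omega_y\le0$ for $|x|\ge R_0$, so that
$$
\Phi(x,0)\le0\ \text{ for }x\le-R_0,\qquad \Phi(\cdot,0)\text{ is nonnegative and nonincreasing on }[R_0,\infty).\tag{2.2}
$$

Let $G(z,z')=\frac1{2\pi}\log\frac{|z-\bar z'|}{|z-z'|}$ be the Green function of $H$, and set
$$\omega_0=\omega1_{B_{R_0}^+},\qquad\omega_1=\omega1_E,\qquad\psi_0=G\omega_0,\qquad\psi_1=\psi-\psi_0 .$$
Then $|\psi_0|\le Cy/(1+r^2)$ and $|\nabla\psi_0|\le C/(1+r^2)$. The function $\psi_1$ is superharmonic in $H$, vanishes on the axis and is $o(r)$. By the Phragmén–Lindelöf and Riesz theorems, $\psi_1=G\omega_1\ge0$. We extend $\psi_0,\psi_1$ as odd functions.

For $a\in\mathbb R$ put $s=|z-a|$, $s'=|z'-a|$ and
$$
d\nu_a=\frac{y\,\omega_1}{\pi s^2}\,dz,\qquad V(a)=\nu_a(H),\qquad k_a=\frac{(s^2-s'^2)^2}{|z-z'|^2|z-\bar z'|^2},\qquad Q(a)=\iint k_a\,d\nu_a\,d\nu_a .
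$$
Note that $V(a)=\partial_y\psi_1(a,0)$ is bounded.

The first lemma does not use the Navier–Stokes equations.

**Lemma 2.1.** *Let $\omega$ be any function on $H$ with $|\omega|\le m$, $\omega\ge0$ in $E$ and $V(0)<\infty$, and let $\psi=G\omega$. For $|a|\ge4R_0$, $\ell>0$ and $a'=a\pm\ell$,*
$$
\ell^{-4}\Big(\int_{B_{2\ell}^+(a)}y\,\omega_1\Big)^2+\ell^{-2}\iint_{B_{2\ell}^+(a)^2}\frac{(x-x')^2yy'}{|z-\bar z'|^4}\,\omega_1(z)\omega_1(z')\le C\big(Q(a)+Q(a')\big),\tag{2.3}
$$
$$
V(a)^2\le C\sup_{\lambda\ge1}Q(\lambda a),\tag{2.4}
$$
$$
\frac\pi2Q(a)\le\liminf_{\varrho\to\infty}\int_{B_\varrho^+(a)}\omega\,\frac{(z-a)\cdot\nabla\psi}{s^2}+\frac{Cm}{|a|}\big(m+V(0)+V(a)\big),\tag{2.5}
$$
*where $C=C(R_0)$.*

*Proof.* We have $s^2-s'^2=(x-x')(x+x'-2a)+y^2-y'^2$. Hence, on $B_{2\ell}^+(a)^2$, the numerators of $k_a$ and $k_{a'}$ add up to at least $C^{-1}[\ell^2(x-x')^2+(y^2-y'^2)^2]$. Their common denominator is
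$$(x-x')^4+2(x-x')^2(y^2+y'^2)+(y^2-y'^2)^2\le|z-\bar z'|^4 .$$
Thus $C(k_a+k_{a'})\ge1+\ell^2(x-x')^2|z-\bar z'|^{-4}$, which gives (2.3).

Next, $k_a\ge(s-s')^2/(s+s')^2\ge\frac19$ unless $\frac12<s/s'<2$. Therefore
$$V(a)^2\le9Q(a)+V(a)\sup_\ell\nu_a(\{\ell/2<s<2\ell\}),$$
and (2.4) follows from (2.3).

A direct computation gives
$$
|\nabla_zG|=\frac{y'}{\pi|z-z'||z-\bar z'|},\qquad (z-a)\cdot\nabla_zG=\frac{(s'^2-s^2)\,yy'}{\pi|z-z'|^2|z-\bar z'|^2}.\tag{2.6}
$$
The second kernel is antisymmetric and has the sign of $s'-s$, while $s^{-2}1_{s<\varrho}$ is nonincreasing in $s$. So the $(\omega_1,\psi_1)$ part of the integral in (2.5) has a nonnegative integrand after symmetrization. By Fatou's lemma its lower limit is at least $\frac\pi2Q(a)$.

On $B^+_{2R_0}$ we have $|\nabla\psi|\le C(m+V(0))$ and $|\nabla\psi_0|\le Cm$. There the other parts contribute at most $Cm(m+V(0))/|a|$. For $r\ge2R_0$, (2.6) gives
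$$|(z-a)\cdot\nabla\psi_0|\,s^{-2}\le Cm\,y\,(r+|a|)\,r^{-3}s^{-2}\le Cm\,|a|^{-1}y\,(r^{-2}+s^{-2}).$$
Integrating against $\omega_1$ proves (2.5). $\square$

**Lemma 2.2.** *For a solution of jet type and $|a|,L\ge4R_0$,*
$$
V(a)^2\le C\big(\max\{\Phi(a,0),0\}+|a|^{-1}\big),\tag{2.7}
$$
$$
\int_{B_L^+}y\,\omega_1\le CL^{3/2},\qquad \iint_{(B_L^+)^2}\frac{(x-x')^2yy'}{|z-\bar z'|^4}\,\omega_1(z)\omega_1(z')\le CL,\tag{2.8}
$$
$$
|u(-L,0)|\le CL^{-1/2},\qquad\int_{B_L}|\mathbf u|\le CL^{3/2}\log L.\tag{2.9}
$$

*Proof.* Multiply the first equation in (2.1) by $(z-a)/s^2$ and integrate over $B_\varrho^+(a)$. The term $\nabla^\perp\omega$ drops out, because $\omega=0$ on the axis. Hence the integral in (2.5) tends to $\pi\Phi(a,0)+O(|a|^{-1})$, and
$$Q(a)\le2\Phi(a,0)+C/|a| .$$
Now (2.7) follows from (2.2) and (2.4), and it implies the first bound in (2.9). We get (2.8) from (2.3) with $a=-L$, $a'=-2L$.

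By (2.6), $\int_{B_L^+}|\nabla_zG|\,dz$ is at most $Cy'\log(2+L/y')$ if $|z'|\le2L$, and at most $CL^2y'/|z'|^2$ otherwise. Since $\omega$ is bounded,
$$\int_{B_L}|\mathbf u|\le C\log L\,\Big(L+\int_{B_{2L}^+}y\,\omega_1\Big)+CL^2V(-L),$$
which completes the proof. $\square$

## 3. Decay and confinement of the vorticity

Set $\mathcal C(L)=\int_{B_L^+}(|\omega|+|\mathbf u|/L)$. We shall work under the provisional bound
$$
|\mathbf u|\le\bar U(r):=\max\{Ar^{-1/3},U\}\quad\text{for }r\ge R_0,\qquad A\ge1,\ U>0.\tag{3.1}
$$

**Lemma 3.1.** *If (3.1) holds, then, with $C$ independent of $A$ and $U$,*
$$
\mathcal C(L)\le CL\bar U(L),\qquad W(L):=\sup_{r\ge L}|\omega|\le C\bar U(L)^{3/2}L^{-1/2}\qquad(L\ge R_0),
$$
$$\int_{L/2<r<2L}|\nabla\omega|^2\le C\bar U(L)^{7/2}L^{-1/2}\qquad(L\ge4R_0).$$

*Proof.* Let $L\ge4R_0$ and $\bar U=\bar U(L)$, so that $L\bar U\ge1$. Since $\omega\ge0$ in $E$, integration by parts against a cut-off gives $\int_{L/3<r<3L}|\omega|\le CL\bar U$. Summing over annuli, we get the bound on $\mathcal C$.

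It also follows that $\int_{L/3<r<3L}\omega^2\le CL\bar U\,W(L/3)$. Caccioppoli's inequality for the vorticity equation then yields
$$\int_{L/2<r<2L}|\nabla\omega|^2\le C\bar U^2\,W(L/3).$$
On every half-circle with radius in $(L/2,L)$, the function $\omega$ vanishes at the ends and, by the maximum principle, reaches the value $W(L)$. Hence
$$W(L)^2\le\frac CL\int_{L/2<r<L}|\omega||\nabla\omega|\le C\bar U^{3/2}L^{-1/2}\,W(L/3).$$
So $q(L)=W(L)L^{1/2}\bar U(L)^{-3/2}$ satisfies $q(L)^2\le Cq(L/3)$. As $q\le C$ on $[R_0,4R_0]$, it is bounded. $\square$

The next lemma says that vorticity cannot cross a band of streamlines whose flux is much larger than the square root of the circulation.

**Lemma 3.2.** *For each $C_*\ge1$ there are $\sigma,\varepsilon>0$ with the following property. Let $t_*\ge0$, $\varpi=\omega-t_*$ and $z_0\in E\cap B_L$, with $t=\varpi(z_0)>0$ and $c=\psi(z_0)\ge1/\varepsilon$. Let $\eta:H\to[0,1]$ be Lipschitz, with $\eta=1$ for $r\le L$ and $\eta=0$ for $r\ge4L$. Assume that*

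- (a) $\varpi\le C_*t\max\{(c/\psi)^6,c/\psi\}$ *in* $E\cap B_{4L}\cap\{\psi>0\}$;
- (b) $\mathcal C(8L)\le\varepsilon c^2$;
- (c) $I_0:=\int_{H\cap\{\varpi>t/8\}}\big((\mathbf u\cdot\nabla\eta)_++|\nabla\eta|^2\big)\le\varepsilon c$.

*Then $\psi\ge\sigma c$ on the component of $\{\varpi>t/2\}\cap E\cap B_L$ that contains $z_0$.*

*Proof.* We choose $\sigma<\frac14$ first and $\varepsilon$ afterwards. Since $\psi\le C$ outside $E$, the set $\{\psi\ge\sigma c/2\}$ lies in $E$. Let $K$ be the component of $\{\psi>2\sigma c\}$ containing $z_0$.

*Step 1: $K$ contains a point where $r>4L$ or $\varpi<t/4$.* Suppose not, and put $\lambda=\omega(z_0)$. In $K$ we have $\omega\ge\lambda/4$ and, by (a), $\psi\le4C_*c$. In $K\cap\{\psi>c/2\}$ we have $\omega\le64C_*\lambda$.

Thus $\phi=(\psi-c/2)_+1_K$ satisfies $-\Delta\phi\le64C_*\lambda$ in $\mathbb R^2$. With $\ell^2=c/(64C_*\lambda)$, its mean over $B_\ell(z_0)$ is at least $c/4$. So $\{\phi>0\}$ fills a fraction at least $1/(16C_*)$ of this disc. Half of that area lies in the convex set
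$$D=B_{N\ell}(z_0)\cap\{y>\ell/(32C_*)\},\qquad N=2^9C_* .$$
The weak Harnack inequality for the nonnegative superharmonic function $\psi_1$ gives $\psi_1\ge3\sigma c$ on $D$, for some $\sigma=\sigma(C_*)$. This fixes $\sigma$.

For large $c$ it follows that $D\subset K$. But $D$ contains a disc of radius $N\ell/4$, and at its center $\psi\ge\frac\lambda{16}(N\ell/4)^2>4C_*c$. This is a contradiction.

*Step 2: an almost solenoidal field.* Choose a smooth $h\ge0$ supported in $(\sigma c,2\sigma c)$, with $\int h=1$ and $ch+c^2|h'|\le C$. Choose a smooth nondecreasing $F$ with $F=0$ below $t/4$, $F=1$ above $t/2$ and $tF'+t^2|F''|\le C$. The field
$$\mathbf X=\eta^2h(\psi)\big(F(\varpi)\mathbf u-\nabla F(\varpi)\big)$$
is Lipschitz and compactly supported in $E$. By (2.1),
$$\operatorname{div}\mathbf X=2\eta h\,(F\mathbf u-F'\nabla\omega)\cdot\nabla\eta-\eta^2\big(hF''|\nabla\omega|^2+h'F'\nabla\psi\cdot\nabla\omega\big).$$
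Hence $\int(\operatorname{div}\mathbf X)_+\le C(I_0+I_1+I_2)/c$, where
$$I_1=c^{-2}\!\!\int_{B_{4L}\cap\{\sigma c/2<\psi<3\sigma c\}}\!\!|\mathbf u|^2,\qquad I_2=t^{-2}\!\!\int_{\{\varpi>t/4,\ \sigma c<\psi<2\sigma c\}}\!\!\eta^2|\nabla\omega|^2 .$$

Test $-\Delta\psi=\omega$ with a truncation of $\psi$ times a cut-off supported in $B_{8L}$. This gives $I_1\le C\,\mathcal C(8L)/c$.

Next test the vorticity equation with $(\varpi-t/8)_+\eta^2\tilde h(\psi)^2$, where $\tilde h$ is a cut-off equal to $1$ on $[\sigma c,2\sigma c]$ and supported in $(\sigma c/2,3\sigma c)$. Since $\mathbf u\cdot\nabla\psi=0$, the drift contributes only the term $\int(\varpi-t/8)_+^2\tilde h^2\eta\,\mathbf u\cdot\nabla\eta$ to the right-hand side. By (a), $\varpi\le Ct$ on the support, and we get $I_2\le C(I_0+I_1)$. So, for small $\varepsilon$,
$$\int(\operatorname{div}\mathbf X)_+\le C\varepsilon<1.\tag{3.2}$$

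*Step 3: conclusion.* Suppose that a simple polygonal arc $\gamma_1\subset\{\varpi>t/2\}\cap E\cap B_L$ joins $z_0$ to a point $z_1$ with $\psi(z_1)<\sigma c$. The field $\mathbf X$ vanishes on the open set
$$\mathcal O=\{\psi<\sigma c\}\cup\{\psi>2\sigma c\}\cup\{\varpi<t/4\}\cup\{r>4L\}.$$
This set contains the connected set $\mathcal O_0=(\mathbb R^2\setminus E)\cup\{r>4L\}$. By the minimum principle in $E$, every component of $\{\psi<\sigma c\}$ and of $\{\varpi<t/4\}$ meets $\mathcal O_0$. Together with Step 1, this shows that a simple polygonal arc $\gamma_2\subset\mathcal O$ joins $z_0$ to $z_1$.

At each point of $\gamma_1\cap\gamma_2$, either $\psi<\sigma c$ or $\psi>2\sigma c$. So some subarc of $\gamma_2$ joins points of the two kinds and does not otherwise meet $\gamma_1$. Close it up along $\gamma_1$ to obtain a Jordan curve. On $\gamma_1$ we have $\mathbf X=h(\psi)\mathbf u$, so the flux of $\mathbf X$ through this curve is $\pm\int h=\pm1$. Since $\int_{\mathbb R^2}\operatorname{div}\mathbf X=0$, this contradicts (3.2). $\square$

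**Lemma 3.3.** *Let $z_n=(x_n,y_n)\in\bar H$ with $R_n=|z_n|\to\infty$. Suppose that (3.1) holds with $U=U_n$ and $A=U_nR_n^{1/3}\ge1$, and put $\delta_n=(R_n/U_n)^{1/2}$. If*
$$\sup_{B_{\delta_n}(z_n)}|\psi_1|=o\big(U_n(y_n+\delta_n)\big),\tag{3.3}$$
*then $\mathbf u(z_n)=o(U_n)$.*

*Proof.* We drop the index on $R,U,\delta$. We first show that
$$\omega\psi\le CU^2\quad\text{in }E\cap\{r\ge R/2\}.\tag{3.4}$$

Let $\kappa(t)=\max\{At^{-1/3},U^2/t\}$. For $t_*>0$, the ratio $\psi/\kappa(\varpi)$ has a finite supremum $N$ over the bounded set $\bar E\cap\{\varpi>0\}$. If $N>0$, it is attained at a point $z_0$. With $t$ and $c=N\kappa(t)$ as in Lemma 3.2, maximality gives (a) with $C_*=1$.

By Lemma 3.1, $|\omega|\le t/8$ for $r\ge L:=C\max\{A^{3/2}/t,U^3/t^2\}$. Hence $I_0=0$ for any $\eta$. Moreover
$$\mathcal C(8L)\le C\kappa(t)^2=Cc^2/N^2,\qquad c\ge N/C .$$
If $N$ were large, Lemma 3.2 would therefore produce a component of $\{\varpi>t/2\}$ that is compactly contained in $E$. This is impossible by the maximum principle. So $N\le C$.

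Letting $t_*\to0$, we obtain $\psi\le C\kappa(\omega)$ in $E$. For $r\ge R/2$, Lemma 3.1 gives $\omega\le CU/\delta$, and (3.4) follows.

By passing to subsequences, it suffices to consider two cases.

If $y_n/\delta$ is bounded, then $\psi_1=o(U\delta)$ and $|\Delta\psi_1|\le CU/\delta$ in $B_\delta(z_n)$. By interpolation, $\nabla\psi_1(z_n)=o(U)$.

If $y_n/\delta\to\infty$, then $\ell:=\delta+\psi_1(z_n)/U=o(y_n)$. The functions $\psi_1(z_n+\ell\,\cdot)/(U\ell)$ are nonnegative, superharmonic and uniformly Lipschitz on discs exhausting $\mathbb R^2$, and they are at most $1$ at the origin. By Liouville's theorem a subsequence converges to a constant. If the constant is positive, their Laplacians are locally bounded by (3.4). If it is zero, then $\ell/\delta\to1$, and the Laplacians are bounded because $\omega\le CU/\delta$. In either case the convergence is in $C^1_{\rm loc}$, so again $\nabla\psi_1(z_n)=o(U)$.

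Finally, $\nabla\psi_0(z_n)=O(R^{-2})=o(U)$. $\square$

**Proposition 3.1.** *For $r\ge R_0$ and $L\ge4R_0$,*
$$
|\mathbf u|\le Cr^{-1/3},\quad|\omega|\le Cr^{-1},\quad|\nabla\omega|\le Cr^{-4/3},\quad\mathcal C(L)\le CL^{2/3},\quad\int_{L/2<r<2L}\!\!|\nabla\omega|^2\le CL^{-5/3}.\tag{3.5}
$$

*Proof.* It is enough to prove the first bound. The others then follow from Lemma 3.1 with $U\to0$, and from interior estimates on discs of radius comparable to $r^{1/3}$.

Suppose the first bound fails. Let $\varrho_n$ maximize $\varrho^{1/3}\max_{r\ge\varrho}|\mathbf u|$ over $[R_0,n]$, and let $U=\max_{r\ge\varrho_n}|\mathbf u|$ be attained at $z_n\in\bar H$. Put $R=|z_n|$ and $\delta=(R/U)^{1/2}$. Then (3.1) holds with $A=UR^{1/3}$, and $U^2\delta=A^{3/2}\to\infty$. We shall verify (3.3), which contradicts $|\mathbf u(z_n)|=U$.

Let $\mathcal A=H\cap\{R/8<r<R/4\}$. For $h>0$ write
$$m=\int_{\mathcal A\cap\{h<y<2h\}}\omega=\alpha_hUR .$$
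We claim that
$$\alpha_h\le C\min\{h/\delta,\ (U^2h)^{-1/3}\}.\tag{3.6}$$
The first bound follows from $\omega\le CU/\delta$. For the second, put $d=C_1h/\alpha_h$ with a large constant $C_1$.

If $d\ge R$, then $\alpha_h\le C_1h/R$, while (2.8) gives $\alpha_h\le CR^{1/2}/(Uh)$. Hence $\alpha_h^3\le C/(U^2h)$.

If $d<R$, consider pairs of points of the layer, with the measure $\omega\otimes\omega$. By the Cauchy–Schwarz inequality, the pairs with $|x-x'|\le d$ have measure at least $m^2d/(2R)=C_1mUh/2$. By Stokes' theorem, a piece of the layer of width $2h$ carries vorticity at most $CUh$. So the pairs with $|x-x'|\le h$ have measure at most $CmUh$. For large $C_1$, the pairs with $h\le|x-x'|\le d$ therefore have measure at least $mUh$. On them the kernel in (2.8) is at least $\alpha_h^2/C$. Thus $\alpha_h^3U^2hR\le CR$, and (3.6) is proved.

Summing (3.6) over dyadic $h$, we get $\int_{\mathcal A}\omega\le CUR\,(U^2\delta)^{-1/4}=o(UR)$. In polar coordinates, (2.1) gives
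$$\Phi(\varrho,0)-\Phi(-\varrho,0)=\int_0^\pi(\omega\,\partial_\theta\psi-\varrho\,\partial_r\omega)\,d\theta .$$
A smooth average of the right-hand side over $\varrho\in(R/8,R/4)$ is at most $C(U/R+R^{-2})\int_{\mathcal A}\omega=o(U^2)$. By (2.2) and (2.7), $V(a)=o(U)$ uniformly for $|a|\ge R/4$.

Choose such an $a$ with $|z_n-a|\le2y_n$. The Fourier series of $G$ gives
$$\int_0^\pi\psi_1(a+\varrho e^{i\theta})\sin\theta\,d\theta\le\frac\pi2\varrho\,V(a)\quad\text{for all }\varrho>0 .$$
With $\varrho=y_n+\delta$, we infer $\int_{B_{4\varrho}^+(a)}y\,\psi_1=o(U\varrho^4)$. Since $\psi_1\ge0$ in $H$ and $|\nabla\psi_1|\le CU$ in $B_{R/2}(z_n)$, (3.3) follows. $\square$

An ordinary cut-off at radius $L$ only gives $|\mathbf u\cdot\nabla\eta|\le CL^{-4/3}$. We need a better one-sided bound. It expresses that the fluid cannot move inward as fast as it moves outward.

**Lemma 3.4.** *For $L\ge4R_0$ there is a Lipschitz $\eta_L:H\to[0,1]$, equal to $1$ for $r\le L$ and to $0$ for $r\ge4L$, such that*
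$$(\mathbf u\cdot\nabla\eta_L)_++|\nabla\eta_L|^2\le CL^{-3/2}\log L .$$

*Proof.* Let $\chi(r)$ be a standard cut-off, supported in $(L,4L)$ and equal to $1$ on $[2L,3L]$. Let $\gamma\subset H$ be a simple polygonal arc that crosses the half-annulus from $r=4L$ to $r=L$. Apply Stokes' theorem to $\chi\mathbf u$ in the part of the half-annulus lying between $\gamma$ and the negative axis. Since $\omega\ge0$, (2.9) gives
$$\int_\gamma\chi\,\mathbf u\cdot d\mathbf l\le\int_{-4L}^{-L}\chi\,u(x,0)\,dx+\frac CL\int_{B_{4L}}|\mathbf u|\le\Gamma:=CL^{1/2}\log L .$$

Define $g(z)$ as the infimum, over polygonal arcs in $H$ from $z$ to $B_L^+$, of
$$\int\Big(\sqrt{\Gamma^2L^{-2}+|\mathbf u|^2/4}\;|d\mathbf l|-\tfrac12\mathbf u\cdot d\mathbf l\Big).$$
The integrand is nonnegative, so removing loops and inserting the factor $\chi$ can only decrease the integral. Hence $g\ge\Gamma-\Gamma/2$ for $r\ge4L$.

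The function $g$ is Lipschitz, and $|\nabla g-\mathbf u/2|^2\le\Gamma^2L^{-2}+|\mathbf u|^2/4$ almost everywhere. Consequently $-\mathbf u\cdot\nabla g\le\Gamma^2L^{-2}$ and, by (3.5), $|\nabla g|\le CL^{-1/3}$. Take $\eta_L=(1-2g/\Gamma)_+$. $\square$

**Proposition 3.2.** *In $H$ we have*
$$\psi_1\le C\,r^{1/123}y^{20/41}=C\,r^{1/3}\big(y/r^{2/3}\big)^{20/41}.\tag{3.7}$$
*For $a\in\mathbb R$, $\varrho>0$, $\Lambda\ge0$ and $L\ge R_0$,*
$$\int_{B_\varrho(a)\cap\{L<r<2L,\ |y|\ge\Lambda L^{2/3}\}}|\mathbf u|^2\le C\varrho\,(1+\Lambda)^{-1/41}.\tag{3.8}$$
*Finally,*
$$r^{1/3}|\mathbf u|\to0\quad\text{as }|y|/r^{2/3}\to\infty.\tag{3.9}$$

What matters here is only that $20/41<1/2$.

*Proof.* We first show that
$$\omega\le C\big(r\psi^{-6}+\psi^{-31/10}\big)\quad\text{in }E\cap\{\psi>0\}.\tag{3.10}$$
For $t_*>0$, let $N$ be the maximum of $\varpi/(r\psi^{-6}+\psi^{-31/10})$ over $\bar E\cap\{\psi>0,\varpi>0\}$, attained at $z_0$. Suppose that $N\to\infty$ along a sequence $t_*\to0$. Put
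$$t=\varpi(z_0),\qquad c=\psi(z_0),\qquad L_0=|z_0|+c^{29/10},\qquad L_j=4^jL_0,\qquad L=L_{65}.$$
We have $t=NL_0c^{-6}\le C/|z_0|$. So $|z_0|\le CN^{-1/2}c^3$, and hence
$$c\to\infty,\qquad c^{29/10}\le L_0=o(c^3),\qquad t\ge c^{-31/10}.$$

We apply Lemma 3.2 with $\eta=\eta_L$. Maximality gives (a) with $C_*=4^{67}$, and (3.5) gives (b). For (c), Lemma 3.4 and Chebyshev's inequality yield
$$I_0\le CL^{-3/2}\log L\cdot L^{2/3}/t\le Cc^{41/60}\log c=o(c).$$
Let $\mathcal F$ be the component of $\{\varpi>t/2\}\cap E\cap B_L$ containing $z_0$. The lemma and (a) give $\sigma c\le\psi\le2C_*c$ on $\mathcal F$. In particular $\mathcal F$ stays away from $\partial E$.

Let $w=(\varpi-t/2)1_{\mathcal F}$ and $\eta=\eta_{L_j}$, with $0\le j\le64$. Test $-\Delta\psi=\omega$ with $w^2\eta^2/\psi$, and test the vorticity equation with $w\eta^2$. This gives
$$\int\frac\omega\psi\,w^2\eta^2\le\int|\nabla(w\eta)|^2=\int w^2\big(\eta\,\mathbf u\cdot\nabla\eta+|\nabla\eta|^2\big).$$
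On $\mathcal F$ we have $\omega/\psi\ge c^{-41/10}/C$, while the last bracket is at most $Cc^{-87/20}\log c$. So, for large $c$,
$$\int_{B_{L_j}}w^2\le c^{-1/5}\int_{B_{L_{j+1}}}w^2 .$$
Iterating, $\int_{B_{L_0}}w^2\le c^{-13}\|\omega\|_2^2$. On the other hand, $w(z_0)=t/2$ and $\nabla\omega$ is bounded, so this integral is at least $t^4/C\ge c^{-62/5}/C$. The contradiction proves (3.10).

Combining (3.10) with $\omega\le C/r$, we get $\omega\le Cr^{1/30}\psi^{-31/10}$. The function $b=r^{1/123}y^{20/41}$ satisfies
$$-\Delta b\ge\tfrac15\,b\,y^{-2}=\tfrac15\,r^{1/30}b^{-31/10}.$$
For large $K$, the function $(\psi-Kb)_+$ is therefore subharmonic in $E$. It vanishes on $\partial E$ and is $o(r)$, so it vanishes identically. This proves (3.7).

Consider a square of side $h$ at height $h$, contained in $B_{CL}$. Caccioppoli's inequality for bounded superharmonic functions and (3.7) bound the integral of $|\nabla\psi_1|^2$ over it by $CL^{2/123}h^{40/41}$. For each dyadic $h$, at most $C\varrho/h$ such squares are needed to cover the set in (3.8). We sum over $h\gtrsim(1+\Lambda)L^{2/3}$, and use (3.5) where $|y|\le L^{2/3}$. As the contribution of $\psi_0$ is negligible, we obtain (3.8).

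Finally, (3.9) follows from (3.7) and Lemma 3.3 with $U_n=CR_n^{-1/3}$. $\square$

## 4. On the asymptotic behavior of Leray solutions in the plane

**Theorem 4.1.** *Let $\mathbf u$ be a Leray solution of jet type with net force $M$. Then $M\ge0$ and*
$$\lim_{|z|\to\infty}|z|^{1/3}\,\big|\mathbf u(z)-\mathcal U_M(z)\,\mathbf e_1\big|=0 .$$

*Proof.* For large $R$ write $z=(RX,R^{2/3}Y)$, and define the functions of $(X,Y)$
$$\mathsf U_R=R^{1/3}u,\qquad\Psi_R=R^{-1/3}\psi,\qquad\mathsf B_R=R^{2/3}\Phi,\qquad\mathsf W_R=R\,\omega .$$

*Step 1: the flow is locally parallel.* Take any sequences $R\to\infty$ and $X_R\to X\ne0$. Put $a=RX_R$, and rescale isotropically:
$$\tilde{\mathbf u}(\zeta)=R^{1/3}\mathbf u(a+R^{2/3}\zeta),\qquad\tilde p(\zeta)=R^{2/3}p(a+R^{2/3}\zeta).$$
The viscosity becomes $R^{-1/3}$. By (3.5) and (2.1), the quantities $\tilde{\mathbf u}$, $\tilde\omega$ and $\nabla\tilde\Phi$ are bounded. So along a subsequence $\tilde{\mathbf u}$ and $\tilde p-\tilde p(0)$ converge locally uniformly to an Euler flow.

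By (3.8), this flow satisfies the hypotheses of the Lemma in the Appendix. It is therefore a shear flow with constant pressure.

We next show that $\tilde p(0)\to0$. Test the momentum equation with $(z-a)/\max\{\varrho,|z-a|\}^2$, where $1\le\varrho\le|a|/2$. The divergence of this field is $2\varrho^{-2}1_{B_\varrho(a)}$, and the viscous term vanishes. By (3.8), $\int_{B_{\varrho'}(a)}|\mathbf u|^2\le C\varrho'$ for all $\varrho'\ge1$. Hence
$$\varrho^{-2}\Big|\int_{B_\varrho(a)}p\Big|\le C\int\frac{|\mathbf u|^2}{\max\{\varrho,|z-a|\}^2}+\frac C{|a|}\le\frac C\varrho .$$
Taking $\varrho=\Lambda R^{2/3}$ with $\Lambda$ arbitrarily large gives $\tilde p(0)\to0$.

With (3.9), we have shown the following.

- (i) $R^{1/3}v\to0$ uniformly in $Y\in\mathbb R$ and locally uniformly in $X\ne0$. Also $\mathsf B_R-\frac12\mathsf U_R^2\to0$ locally uniformly in $\{X\ne0\}$.
- (ii) A subsequence of $\mathsf U_R(X_R,\cdot)$ converges uniformly on $\mathbb R$. The limit is even, continuous, nonincreasing in $|Y|$ (because $\omega\ge0$ in $E$), and tends to zero at infinity.

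For $X<0$ we have $\mathsf B_R(X_R,0)\le0$ by (2.2). So the limit in (ii) vanishes at $Y=0$, and hence everywhere.

*Step 2: compactness in $X$.* Let $I\subset(0,\infty)$ be a compact interval. Let $\mathcal G$ be smooth and vanish near $(-\infty,0]$. By (i) and (3.9), if $\Lambda$ is large, then $\mathcal G(\mathsf B_R)=0$ on $I\times\{\pm\Lambda\}$ for all large $R$.

By (2.1), $\mathbf u\cdot\nabla\Phi=-u\,\omega_y+v\,\omega_x$. Multiply this by $\mathcal G'(\mathsf B_R)\,\phi(X,\Psi_R)$, where $\phi$ is smooth and vanishes for $X\notin I$. Integrating over $I\times(-\Lambda,\Lambda)$ and using $\mathbf u\cdot\nabla\psi=0$, we get
$$
\iint\mathcal G(\mathsf B_R)\,\mathsf U_R\,\phi_X\,dX\,dY=\iint\phi\,\mathcal G'(\mathsf B_R)\Big(\mathsf U_R\,\partial_Y\mathsf W_R-(R^{1/3}v)(R^{5/3}\omega_x)\Big)dX\,dY.\tag{4.1}
$$
Here $\phi_X$ is the derivative in the first argument. By (3.5), $\partial_Y\mathsf W_R$ and $R^{5/3}\omega_x$ are bounded in $L^2(I\times\mathbb R)$.

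Take $\phi=\phi(X)$. Then (4.1) shows that the functions
$$X\mapsto\int_{-\Lambda}^\Lambda\mathcal G(\mathsf B_R)\,\mathsf U_R\,dY$$
are bounded in $H^1(I)$. Pass to a subsequence along which they converge uniformly, for an exhausting sequence of intervals $I$ and a countable dense family of $\mathcal G$.

For any limit profile $\mathsf U_*$ in (ii) at the station $X$, the numbers $\int\mathcal G(\mathsf U_*^2/2)\,\mathsf U_*\,dY$ are now prescribed. They determine the distribution function of $\mathsf U_*$, and hence $\mathsf U_*$ itself, by monotonicity. So $\mathsf U_R$ converges uniformly on each $I\times\mathbb R$ to a continuous $\mathsf U\ge0$, and $\Psi_R\to\Psi=\int_0^Y\mathsf U$ locally uniformly.

*Step 3: the limit equation.* We have $\mathsf W_R=-\partial_Y\mathsf U_R+R^{-1/3}\partial_X(R^{1/3}v)$. So $\mathsf U_Y$ is bounded on $I\times\mathbb R$, and $\partial_Y\mathsf W_R\to-\mathsf U_{YY}$ weakly in $L^2(I\times\mathbb R)$.

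Pass to the limit in (4.1), and write $\mathcal G(\mathsf U^2/2)=g(\mathsf U)$. For $\phi\in C_0^\infty((0,\infty)\times\mathbb R)$ we get
$$\iint g(\mathsf U)\,\mathsf U\,\phi_X=-\iint\phi\,g'(\mathsf U)\,\mathsf U_{YY}=\iint\phi_\Psi\,g'(\mathsf U)\,\mathsf U\mathsf U_Y+\iint\phi\,g''(\mathsf U)\,\mathsf U_Y^2 .$$
Choose $g''\ge0$ supported in $[\epsilon,2\epsilon]$, with integral one. The last term is at most $C\int_I\sup_{\{\mathsf U(X,\cdot)\le2\epsilon\}}|\mathsf U_Y|\,dX$. This tends to zero with $\epsilon$, since for almost every $X$ the function $\mathsf U(X,\cdot)$ is nonnegative with a uniformly continuous derivative. Therefore
$$\iint\Big(\mathsf U^2\phi_X+\tfrac12\mathsf U^3\phi_{\Psi\Psi}\Big)dX\,dY=0 .$$

Define $q(X,\Psi(X,Y))=\mathsf U(X,Y)$, and set $q(X,\cdot)=0$ outside the range of $\Psi(X,\cdot)$. Since $d\Psi=\mathsf U\,dY$, we have shown that
$$q_X=\tfrac12(q^2)_{\Psi\Psi}\quad\text{in }\mathcal D'((0,\infty)\times\mathbb R),\qquad 0\le q\le CX^{-1/3}.\tag{4.2}$$

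*Step 4: the initial datum.* By (3.7) and the concavity of $\Psi$ in $Y>0$,
$$|\Psi|\le CX^{1/123}|Y|^{20/41},\qquad\mathsf U\le\Psi/Y\le CX^{1/123}|Y|^{-21/41}.\tag{4.3}$$
Let $\chi\in C_0^\infty(\mathbb R)$ equal $1$ near $0$, and put $\mathbf Z=-\nabla^\perp\big(y\,\chi(x/R)\chi(y/R)\big)$. This field is solenoidal and equals $\mathbf e_1$ on $\operatorname{supp}\mathbf f$. Hence
$$M=-\int\mathbf u\otimes\mathbf u:\nabla\mathbf Z-\int\mathbf u\cdot\Delta\mathbf Z .$$
The last integral is $O(R^{-1/3})$. By (3.8), the region $|Y|\ge\Lambda$ contributes $O(\Lambda^{-1/41})$ to the first. Letting $R\to\infty$ and then $\Lambda\to\infty$, we get
$$M=-\int_0^\infty\chi'(X)\int\mathsf U^2\,dY\,dX .$$
The inner integral is continuous in $X$, by (4.3). As $\chi$ is arbitrary,
$$\int q\,d\Psi=\int\mathsf U^2\,dY=M\quad\text{for all }X>0 .$$
In particular $M\ge0$.

Fix $\epsilon>0$. For small $X$, (4.3) shows that $|\Psi|>\epsilon$ forces $|Y|>1$, so that $\int_{|\Psi|>\epsilon}q\,d\Psi\le CX^{2/123}$. Thus $q(X,\cdot)\to M\delta_0$ narrowly as $X\to0$.

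*Step 5: identification.* We use Pierre's uniqueness theorem [20]. It states that two nonnegative distributional solutions of the equation in (4.2) coincide if they are integrable on each $(0,T)\times\mathbb R$, are bounded for $X\ge\tau>0$, and converge narrowly to the same finite measure as $X\to0$. So $q$ is the Barenblatt solution
$$q=\frac{(36\beta^2X^{2/3}-\Psi^2)_+}{6X},\qquad 48\beta^3=M .$$
Solving $\Psi_Y=q(X,\Psi)$ with $\Psi(X,0)=0$ gives $\Psi=6\beta X^{1/3}\tanh(\beta Y/X^{2/3})$. Hence $\mathsf U=\mathcal U_M$, whatever the subsequence.

Now let $|z_n|\to\infty$. If $|y_n|/|z_n|^{2/3}$ is bounded, we apply the above with $R=|z_n|$, so that $|X|\to1$. If it tends to infinity, we use (3.9) and the bound $\mathcal U_M\le C|y|^{-1/2}$. In both cases the assertion follows. $\square$

We next construct solutions of jet type.

**Theorem 4.2.** *Let $\Omega=\mathbb R^2$, and let $\mathbf f_0\in C_0^\infty(\mathbb R^2)$ be symmetric with $\int\mathbf f_0=M_0\mathbf e_1$, $M_0>0$. There is $\epsilon_0>0$ such that, for $0<\epsilon<\epsilon_0$, problem (1.1) with $\mathbf f=\epsilon\mathbf f_0$ has a Leray solution of jet type. This solution satisfies (1.3) with $M=\epsilon M_0$. If $y\operatorname{curl}\mathbf f_0\ge0$, one may take $\epsilon_0=\infty$.*

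*Proof.* Put $g=\operatorname{curl}\mathbf f_0$. As $r\to\infty$,
$$Gg=\frac{M_0\,y}{2\pi r^2}\big(1+O(1/r)\big).$$
Fix $R_0\ge1$ such that $\operatorname{supp}\mathbf f_0\subset B_{R_0}$ and $Gg/y$ has a positive lower bound on $r=R_0$.

*Step 1: a linear problem.* For $n>4R_0$ and a bounded solenoidal $\mathbf b$, let $w$ solve
$$-\Delta w+\mathbf b\cdot\nabla w=g\ \text{ in }B_n^+,\qquad w=0\ \text{ on }\partial B_n^+ .\tag{4.4}$$
Test with $(\pm w-k)_+$, so that the drift term vanishes. Then use Sobolev's inequality on $B_{R_0}^+$ for functions vanishing on the axis. Stampacchia's iteration and the maximum principle give $|w|\le C$, independently of $\mathbf b$ and $n$.

There is $\tau>0$ such that
$$n\ge1/\tau\ \text{ and }\ \sup_{B_{1/\tau}^+}|\mathbf b|\le\tau\quad\Longrightarrow\quad w\ge0\text{ in }B_n^+\cap E .\tag{4.5}$$
Indeed, as $\tau\to0$ such solutions converge in $C^1_{\rm loc}(\bar H)$ to the only bounded solution of the limit problem, which is $Gg$. So $w\ge0$ on $r=R_0$ for small $\tau$, and the maximum principle applies. If $g\ge0$ in $H$, then $w\ge0$ for every $\mathbf b$.

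*Step 2: approximate solutions.* Given $\omega\in C(\overline{B_n^+})$, extended by zero, let $\psi=G\omega$ and let $\mathbf u$ be its velocity. If $g\ge0$ in $H$, put $\lambda=1$. Otherwise put
$$\lambda=\min\Big\{1,\ \tau\big/\sup_{B^+_{1/\tau}}|\mathbf u|\Big\}.$$
Let $w$ solve (4.4) with $\mathbf b=\lambda\mathbf u$. By Schauder's theorem, the map $\omega\mapsto\epsilon w$ has a fixed point. It satisfies $|\omega|\le C\epsilon$, and $\omega\ge0$ in $E$ by Step 1.

For $a\le-4R_0$, test its equation with the harmonic function $\zeta=\arg(z-a)\in[0,\pi]$. We have $\partial_n\omega\le0$ on the part of $\partial B_n^+$ where $\zeta\ne0$. Hence
$$\lambda\int\omega\,\frac{(z-a)\cdot\nabla\psi}{|z-a|^2}+\int_{\partial B_n^+}\zeta\,|\partial_n\omega|=\epsilon\int g\,\zeta\le\frac{C\epsilon}{|a|}.$$
Let $\mathcal V=\sup_{a\le-4R_0}V(a)$. This is finite, and $V(0)\le C\mathcal V$. By (2.4) and (2.5),
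$$\lambda V(a)^2+\int_{\partial B_n^+}\zeta\,|\partial_n\omega|\le\frac{C\epsilon(1+\epsilon+\mathcal V)}{|a|}.\tag{4.6}$$
By (2.6), we also have $|\mathbf u|\le C_L(\epsilon+\mathcal V)$ on $B_L^+$ for each $L$.

Suppose that $\lambda<1$ and $\epsilon$ is small. Then $\tau\le\lambda\,C_{1/\tau}(\epsilon+\mathcal V)$, so $\mathcal V\ge\lambda\mathcal V\ge c_\tau>0$. But (4.6) gives $c_\tau\mathcal V\le C\epsilon(2+\mathcal V)$, which is impossible for $\epsilon<\epsilon_0$.

Hence $\lambda=1$ in all cases, and (4.6) bounds $\mathcal V$ independently of $n$.

*Step 3: passage to the limit.* Testing with $\psi$ gives
$$\int\omega^2=\epsilon\int g\,\psi+\int_{\partial B_n^+}\psi\,\partial_n\omega .$$
On $r=n$ we have $\psi\ge\psi_0\ge-C\zeta$, with $a=-4R_0$. So (4.6) bounds $\|\nabla\mathbf u\|_2=\|\omega\|_2$ independently of $n$.

Extend the fields symmetrically and let $n\to\infty$. A subsequence converges locally smoothly to a symmetric solution of the Navier–Stokes equations in $\mathbb R^2$, with $\nabla\mathbf u\in L^2$ and $\omega\ge0$ in $E$.

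By [18], every solution with finite Dirichlet integral in a plane exterior domain converges uniformly to a constant vector at infinity. This vector is zero, because (4.6) gives $|\mathbf u(a,0)|\le C|a|^{-1/2}$ for $a\le-4R_0$. So the solution is of jet type, and Theorem 4.1 applies. $\square$

**Remark 4.1.** Every force $\varphi(|z|)\mathbf e_1\in C_0^\infty$ with $\varphi$ nonincreasing satisfies $y\operatorname{curl}\mathbf f\ge0$. Thus a smoothed point force of any strength drives a flow with the asymptotics (1.3). Theorem 4.2 also shows that the plane analogue of the smallness condition in [8] fails at large radii for arbitrarily small data: for these solutions, $R\,\|\mathbf u(R,\cdot)\|_{L^{\mathsf s}(S^1)}\to\infty$ for every $\mathsf s\ge1$.

## 5. The three-dimensional case

Here the argument of Section 2 alone yields the sharp rate. We use cylindrical coordinates $(\rho,\theta,x_3)$.

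**Theorem 5.1.** *Let $\mathbf u$ be a Leray solution with $n=3$ that is axisymmetric, has no swirl and has zero flux. Suppose that $\omega_\theta$ has one sign on one sphere $\partial B_{R_0}$, where $B_{R_0}$ contains $\mathbb R^3\setminus\Omega$ and $\operatorname{supp}\mathbf f$. Then*
$$D^\alpha\mathbf u=O(|x|^{-1-|\alpha|})\quad\text{for all }\alpha .$$

*Proof.* After a reflection and a cut-off, we may assume that $\omega_\theta\ge0$ on $\partial B_{R_0}$, and that the solution is smooth in $\mathbb R^3$ with $\mathbf f\in C_0^\infty(B_{R_0})$. The derivatives of $\mathbf u$ and the normalized pressure tend to zero at infinity [7, Theorem X.5.1].

Let $\psi$ be the Stokes stream function and $\xi=\omega_\theta/\rho$. With $\Delta_5=\Delta+\frac2\rho\partial_\rho$, the axisymmetric Laplacian of $\mathbb R^5$, we have
$$-\Delta_5(\psi/\rho^2)=\xi,\qquad\nabla\Phi=-\xi\nabla\psi+\Delta\mathbf u+\mathbf f,\qquad\Delta_5\xi=\mathbf u\cdot\nabla\xi\ \ (r:=|x|\ge R_0).$$
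So $\xi\ge0$ for $r\ge R_0$. On the axis $\partial_3\Phi=-2\xi$ for $r\ge R_0$. Hence $\Phi(a)\le0$ at $a=-R\,\mathbf e_3$, for $R\ge4R_0$.

Put $s=|x-a|$ and $s'=|x'-a|$. Integrating $\nabla\Phi$ against $(x-a)/s^3$, we get
$$\lim_{\varrho\to\infty}\int_{B_\varrho(a)}\xi\,\frac{(x-a)\cdot\nabla\psi}{s^3}=4\pi\Phi(a)+O(R^{-2})\le CR^{-2}.\tag{5.1}$$

Split $\xi=\xi_0+\xi_1$ at $r=R_0$, and split $\psi=\psi_0+\psi_1$ accordingly. The Newtonian potential $\psi_1/\rho^2$ is bounded, so $\int\xi_1\rho^2(r^{-3}+s^{-3})\,dx\le C$. Also, for $r\ge R_0$,
$$|(x-a)\cdot\nabla\psi_0|\,s^{-3}\le C\rho^2(r^{-3}s^{-3}+r^{-4}s^{-2})\le CR^{-2}\rho^2(r^{-3}+s^{-3}).$$
The terms of (5.1) that contain $\xi_0$ or $\psi_0$ are therefore $O(R^{-2})$.

Next, $\psi_1=\int\mathcal G(x,x')\,\xi_1(x')\,dx'$, where
$$\mathcal G=\frac{\rho^2\rho'^2}{8\pi^2}\int_0^{2\pi}\frac{\sin^2\alpha\,d\alpha}{\big(\rho^2+\rho'^2-2\rho\rho'\cos\alpha+(x_3-x_3')^2\big)^{3/2}} .$$
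For fixed directions of $x-a$ and $x'-a$, this is $\sqrt{ss'}$ times a decreasing function of $s/s'+s'/s$. Hence $(x-a)\cdot\nabla_x\mathcal G-\frac12\mathcal G$ is antisymmetric and has the sign of $s'-s$. Its contribution to (5.1) is nonnegative after symmetrization. What remains is $\int\xi_1\psi_1s^{-3}\le CR^{-2}$, and so
$$\int_{B_R}\xi_1\psi_1\le CR .$$

Let $\mathbf u_j$ be the velocity generated by $\xi_11_{\{2^j\le r<2^{j+1}\}}$. By positivity, $\|\mathbf u_j\|_2^2\le C2^j$. Since $\mathbf u_j$ is harmonic in $B_{2^j}$, we also have $|\mathbf u_j|\le C2^{-j}$ in $B_{2^{j-1}}$. Summing over $j$ gives $\int_{B_R}|\mathbf u|^2\le CR$.

Thus the rescaled solutions $\mathbf v=R\,\mathbf u(R\,\cdot)$ are bounded in $L^2(B_4)$. Take concentric balls $B\subset B'\subset B_4\setminus B_1$, with radii in $[\frac12,1]$ differing by $d$, and a cut-off $\chi$ between them. Test the equation with $\chi\mathbf v-\mathbf w$, where $\mathbf w$ is the Bogovskiĭ solution of $\operatorname{div}\mathbf w=\mathbf v\cdot\nabla\chi$ in $B'$. This gives
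$$\|\nabla\mathbf v\|_{2,B}^2\le\frac Cd\big(\|\nabla\mathbf v\|_{2,B'}+\|\mathbf v\|_{3,B'}^3\big)\le\frac Cd\big(1+\|\nabla\mathbf v\|_{2,B'}^{3/2}\big).$$
The usual iteration over the radii bounds $\nabla\mathbf v$ locally in $L^2$. Interior regularity then bounds all derivatives of $\mathbf v$, which is the assertion. $\square$

**Remark 5.1.** Let $\Omega=\mathbb R^3$, and let $\mathbf f\in C_0^\infty$ be axisymmetric without swirl, with $\operatorname{curl}\mathbf f\cdot\mathbf e_\theta\ge0$. Leray's construction gives a solution in this symmetry class, and by the maximum principle every such solution has $\xi\ge0$. All of them therefore decay like $|x|^{-1}$, however large $\mathbf f$ is. Whether they approach a Landau solution remains open.

## Appendix

**Lemma.** *Let $\psi$ be odd in $y$, with $\mathbf u=(\psi_y,-\psi_x)$ and $\omega=-\Delta\psi$ bounded in $\mathbb R^2$, and with $\psi\ge0$ and $\omega\ge0$ in $H$. Suppose that $\nabla\Phi=-\omega\nabla\psi$ for some $\Phi$, and that*
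$$\int_{B_\varrho(a)\cap\{|y|\ge\Lambda\}}|\mathbf u|^2\le C\varrho\,(1+\Lambda)^{-1/41}\qquad(a\in\mathbb R,\ \varrho>0,\ \Lambda\ge0).\tag{A.1}$$
*Then $v\equiv0$, and $p=\Phi-\frac12|\mathbf u|^2$ is constant.*

*Proof.* We have $\psi\in W^{2,q}_{\rm loc}$ for all $q<\infty$. Hence $\psi\in C^1$, and its critical values form a null set [4]. The Euler equations can be written as
$$\mathbf J:=u\nabla v-v\nabla u=\nabla^\perp p .\tag{A.2}$$

*Step 1: the Lemma holds if $u\ge0$.* Test $\operatorname{div}\mathbf J=0$ with $\chi^2\arctan\frac v{u+\epsilon}$, where $\chi$ is a cut-off of $B_\varrho$. We get
$$\int\chi^2\,\frac{|\mathbf J|^2+\epsilon\,\mathbf J\cdot\nabla v}{(u+\epsilon)^2+v^2}\le\pi\int\chi\,|\mathbf J||\nabla\chi| .$$
The term with $\epsilon\,\mathbf J\cdot\nabla v$ tends to zero with $\epsilon$, by dominated convergence. So
$$\int_{\{\mathbf u\ne0\}}\chi^2\,\frac{|\mathbf J|^2}{|\mathbf u|^2}\le\pi^2\int|\mathbf u|^2|\nabla\chi|^2\le\frac C\varrho .$$
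Thus $\mathbf J=0$ and $p$ is constant. The direction of $\mathbf u$ is then locally constant where $\mathbf u\ne\mathbf 0$. Since $\operatorname{div}\mathbf u=0$, each nontrivial streamline is a whole straight line on which $\mathbf u$ is constant. It cannot cross the axis, so $v=0$.

*Step 2: Bernoulli's law. Suppose that $0\le y_1<y_2$, that $\psi(x,y_1)=\psi(x,y_2)=h$, and that $\psi(x,\cdot)>h$ on $(y_1,y_2)$. Then $\Phi(x,y_1)=\Phi(x,y_2)$.*

By approximating $h$ from above, we may assume that $h>0$ is a regular value. The set $\{\psi<h\}$ contains the lower half-plane, and it is connected. Indeed, if $D$ were another component, then $(h-\psi)1_D$ would be a bounded nonconstant subharmonic function on $\mathbb R^2$.

Each component of $\{\psi=h\}$ separates the plane into two parts. One part contains $\{\psi<h\}$, so the other is a component of $\{\psi>h\}$. Hence the two points lie on the same regular level curve, and $\Phi$ is constant along it.

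*Step 3: envelopes.* Call *envelope* a Lipschitz function $\phi$, defined on $\bar H$ or on a strip $0\le y\le Y$, such that:

- $0\le\phi\le\psi$, and $\phi$ is nondecreasing in $y$;
- $\phi$ is constant on every vertical segment contained in $\{\phi<\psi\}$.

Examples are $\phi_Y(x,y)=\min_{[y,Y]}\psi(x,\cdot)$ and $\phi_\infty(x,y)=\inf_{[y,\infty)}\psi(x,\cdot)$.

Call *feet* the lower endpoints of the components of $\{y:\phi(x,y)<\psi(x,y)\}$. At a foot, $u\ge0$. Let $S_\phi(x)$ be the supremum of $u^2$ over the feet, or zero if there are none.

Locally uniform limits of uniformly Lipschitz envelopes are envelopes. A foot with $u>0$ persists under small perturbations of $x$, of $\phi$ in $C^0_{\rm loc}$, and of $\psi$ in $C^1_{\rm loc}$. Thus $S_\phi(x)$ is lower semicontinuous in $(x,\phi,\psi)$.

*We claim that if $\phi$ is an envelope on $\bar H$ and $S_\phi=0$ almost everywhere, then $\phi=\psi$, and hence $u\ge0$.*

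By semicontinuity, $S_\phi\equiv0$. Suppose that $\phi<\psi$ on a segment $I\times\{y_0\}$, and put $h(x)=\phi(x,y_0)$.

Assume first that $h$ is constant on $I$. Slide a narrow convex parabola down from this segment until it first touches $\{\psi=h\}$. The touching point is a foot. Hopf's lemma for the superharmonic function $\psi$ gives $u>0$ there, which is a contradiction.

Assume next that $h$ is not constant. Then $h(x)$ is a positive regular value of $\psi$ for a set of $x\in I$ of positive measure.

Near a point where $\mathbf u\ne\mathbf 0$, (A.2) shows that $\vartheta=\arg\mathbf u$ solves
$$\Delta\vartheta+\nabla\log|\mathbf u|^2\cdot\nabla\vartheta=0 ,$$
with coefficients in $L^q$, $q>2$. So $\vartheta\in C^1$. By the similarity principle [22], $\vartheta$ is either locally constant or has isolated critical points. The points with a vertical tangent on a $C^1$ curve project onto a null set. Hence, for almost every $x$, each zero of $u(x,\cdot)$ with $v\ne0$ is either a strict local extremum of $\psi(x,\cdot)$ or a point near which $\psi(x,\cdot)$ is constant.

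Fix an $x$ with both properties, and let $y_-$ be the least $y$ with $\phi(x,y)=h(x)$. Then $\psi(x,\cdot)\ge h(x)$ above $y_-$, while $\psi(x,\cdot)<h(x)$ at points below $y_-$ and arbitrarily close to it. So $\psi(x,y_-)=h(x)$, and $y_-$ is of neither of the two kinds above. Therefore $u(x,y_-)>0$, and $y_-$ is a foot. This contradiction proves the claim.

*Step 4: vertical momentum balance.* Let $w=\psi-\phi_Y$ on $0\le y\le Y$. For fixed $x$, we have $w_y=u$ on the components $(y_1,y_2)$ of $\{w>0\}$, and $w_y=0$ almost everywhere else. At an upper endpoint $y_2<Y$ we have $u=0$.

Since $\Phi_y=-\omega u$, Step 2 gives $\int w_y\,\omega\,dy=0$ for almost every $x$. Inserting $\omega=-u_y-\psi_{xx}$, we obtain
$$\tfrac12S_{\phi_Y}(x)\le\tfrac12\sum u(x,y_1)^2\le\tfrac12u(x,Y)^2+\int_0^Yw_y\,\psi_{xx}\,dy .\tag{A.3}$$

For $0\le\chi\in C_0^\infty(\mathbb R)$ we claim that
$$\iint\chi(x)\,w_y\,\psi_{xx}\le-\iint\chi'(x)\,w_y\,\psi_x .\tag{A.4}$$
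This does not use the equation. We may therefore mollify $\psi$ in $x$, since $\psi_{xx}$ then converges strongly in $L^2_{\rm loc}$ and $w_y$ converges weakly.

At a point of $\{w>0\}$ where $\phi_Y$ is differentiable, $\partial_x\phi_Y=\psi_x(x,y_2)$. Hence
$$\int_{y_1}^{y_2}w_x\,\psi_{xy}\,dy=-\tfrac12\big(\psi_x(x,y_1)-\psi_x(x,y_2)\big)^2\le0 .$$
Since $w=0$ for $y=0$ and for $y=Y$,
$$\iint\chi\,w_y\psi_{xx}=\iint(\chi'w+\chi w_x)\,\psi_{xy}\le\iint\chi'w\,\psi_{xy}=-\iint\chi'w_y\psi_x ,$$
which is (A.4).

Now let $\chi=1$ on $[-\varrho,\varrho]$, with support in $[-2\varrho,2\varrho]$. By (A.1), there is $Y\in(\varrho,2\varrho)$ with $\int\chi\,u(x,Y)^2dx\le C\varrho^{-1/41}$. Letting $\varrho\to\infty$ in (A.3) and (A.4), and using Fatou's lemma, we get
$$\int_{\mathbb R}S_{\phi_\infty}\,dx\le C\liminf_{\varrho\to\infty}\frac1\varrho\int_{B_\varrho}|uv|<\infty .\tag{A.5}$$

*Step 5: conclusion.* Translate $(\psi,\phi_\infty)$ horizontally along any sequence $|x_n|\to\infty$. A subsequence converges to a flow satisfying the hypotheses of the Lemma, together with an envelope. By (A.5) and semicontinuity, $S=0$ almost everywhere for the limit. By Steps 3 and 1, the limit has $v=0$.

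Hence $v(x,y)\to0$ as $|x|\to\infty$, locally uniformly in $y$. Together with (A.1), this shows that the lower limit in (A.5) is zero. So $S_{\phi_\infty}=0$ almost everywhere, and Steps 3 and 1 complete the proof. $\square$
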